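\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
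\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Discrete subgroups containing a lattice of $\SL_2(\R)$]{Discrete subgroups of $\SL_3(\R)$\\ containing a lattice of $\SL_2(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\SL_3(\R)$ and let $H<G$ be the upper left copy of $\SL_2(\R)$.
We prove that a Zariski dense discrete subgroup $\Ga<G$ which contains a lattice of $H$ is a lattice of $G$.
This answers Nori's question from 1983 for the pair $(G,H)$.
More generally, a single finite $H$-invariant measure on $\Ga\ba G$ forces finite volume.
The lattice of $H$ may be cocompact, so the result also produces generators for finite index subgroups of cocompact arithmetic groups.
The proof uses Marstrand's projection theorem to show that the leafwise measures of a conformal measure have nearly full dimension.
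\end{abstract}

\maketitle

\section{Introduction}

Several theorems say that a Zariski dense discrete subgroup of a simple Lie group of higher rank is a lattice as soon as it is large in some sense.
It is enough that it be convex cocompact (Kleiner-Leeb \cite{KL}, Quint \cite{Qu}), that its locally symmetric space have bounded injectivity radius (Fr\k{a}czyk-Gelander \cite{FG}), or that it admit a finite Bowen-Margulis-Sullivan measure (Fr\k{a}czyk-Lee \cite{FL}).
These hypotheses involve the whole group.
The present paper is about a hypothesis which involves only one Fuchsian subgroup.

\subsection*{Nori's question}
The following problem dates from 1983; see \cite[Problem 1]{CV} and \cite[Question 8.3]{Fi}.

\begin{question}[Nori]
For which algebraic subgroups $H$ of a semisimple real algebraic group $G$ is every Zariski dense discrete subgroup of $G$ that meets $H$ in a lattice itself a lattice?
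\end{question}

In higher rank simple groups, horospherical subgroups have this property, by work of Oh \cite{Oh1}, Benoist-Oh \cite{BO} and Benoist-Miquel \cite{BM}.
Chatterji-Venkataramana \cite{CV} obtained positive answers in many cases where $H$ is simple of rank at least two, for instance for groups containing the upper left $\SL_3(\Z)$ in $\SL_n(\R)$.
Danciger-Gu\'eritaud-Kassel \cite{DGK} gave negative answers for certain embeddings into larger linear groups.
Fisher's survey \cite{Fi} singles out $\SL_2(\R)<\SL_3(\R)$ as an open case.
The closest result we know in this case is due to Dey-Hurtado \cite{DH}: a Zariski dense subgroup of $\SL_3(\Z)$ containing the standard $\SL_2(\Z)$ has full limit set.

From now on
$$
G=\SL_3(\R),\qquad H=\begin{pmatrix}\SL_2(\R)&0\\0&1\end{pmatrix}.
$$
The usual tools do not apply to this pair.
Lattices of $H$ are not superrigid, and they need not contain unipotent elements.
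They are also too small for property (T) to help.
A lattice of $H$ has about $X$ elements with $\norm{\ga}\norm{\ga^{-1}}\le X$ and a lattice of $G$ has about $X^2$, while property (T) only excludes exponents strictly between $3/2$ and $2$.
Our main result is the following.

\begin{thm}\label{thm.main}
Let $\Ga<G$ be a Zariski dense discrete subgroup.
If $\Ga$ contains a lattice of $H$, then $\Ga$ is a lattice of $G$.
\end{thm}

We do not address the irreducible embedding, whose image is $\SO(2,1)^\circ$.

\subsection*{Finite invariant measures}
The criterion of \cite{FL} rests on the high entropy method \cite{EKL}.
That method starts from a finite measure invariant under the diagonal group, and needs nontrivial leafwise measures along root groups from two different copies of $\SL_2$.
It says nothing about the Haar measure on a closed orbit of $\GL_2(\R)$.
We show that such measures also detect lattices.

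\begin{thm}\label{thm.meas}
For a Zariski dense discrete subgroup $\Ga<G$, the following are equivalent:
\begin{enumerate}
\item $\Ga$ is a lattice;
\item $\Ga\ba G$ carries an $H$-invariant probability measure;
\item $\Ga\ba G$ carries a probability measure invariant under the upper triangular subgroup of $H$.
\end{enumerate}
In particular, if some $H$-orbit in $\Ga\ba G$ is bounded, then $\Ga$ is a lattice.
\end{thm}

Theorem \ref{thm.main} has the following consequences.

\begin{cor}\label{cor.arith}
A non-arithmetic lattice of $H$ is not contained in any Zariski dense discrete subgroup of $G$.
\end{cor}

\begin{cor}\label{cor.gen}
Let $\Lambda<G$ be a lattice containing a lattice $\Delta$ of $H$.
If $\ga\in\Lambda$ and $\ga_{33}(\ga^{-1})_{33}\ne1$, then $\Delta$ and $\ga\Delta\ga^{-1}$ generate a subgroup of finite index in $\Lambda$.
\end{cor}

Corollary \ref{cor.gen} applies, for example, to the cocompact lattice
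$$
\Lambda=\{g\in\SL_3(\Z[\sqrt[4]2]):\bar g^{\,t}g=1\},\qquad \overline{\sqrt[4]2}=-\sqrt[4]2,
$$
and to any finite index subgroup $\Delta$ of $\Lambda\cap H$.
It is an analogue, for groups without unipotent elements, of generation theorems such as \cite{Ve}.

\subsection*{Idea of the proof}
Suppose that $\Ga$ is not a lattice, and let $L\simeq\GL_2^+(\R)$ be the connected normalizer of $H$.
Two conjugates of $L$ in general position share a one-parameter subgroup.
Conjugation by this subgroup moves the two corresponding Fuchsian lattices in a compact family, but it cannot change the numbers $\ga_{33}(\ga^{-1})_{33}$.
This forces a periodicity, and reduces the problem to the case where $\Ga\cap L$ is a lattice of $L$.

We then count the $\Ga$-conjugates of the idempotent $\diag(0,0,1)$.
Let $\beta$ be their growth exponent.
The construction of Patterson \cite{Pat} gives a conformal measure $\nu$ of exponent $\beta$.
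A divergence argument in the style of Dal'bo-Otal-Peign\'e \cite{DOP} gives $\beta>1$, and property (T) gives $\beta<2$.

Since $\nu$ is invariant under $\Ga\cap L$, it defines an invariant measure for a geodesic flow on $(\Ga\cap L)\ba L$.
The entropy of this measure can be read in two ways.
First, it is the dimension of the leafwise measures.
As in \cite{FL}, these are conditional measures of $\nu$, so their dimension is invariant under all of $\Ga$.
Second, the entropy bounds the dimension of a radial projection of the set formed by the images of our idempotents in $\PP^2$.
That set has dimension at least $\beta>1$, and $\Ga$ lets us move the center of projection.
Marstrand's theorem then shows that the entropy is nearly maximal on a $\Ga$-invariant set of positive measure.
In the limit, the Haar measure is conformal of exponent $\beta$, which is possible only for $\beta=2$.

Only countably many centers of projection are available.
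We get around this by using Kaufman's form of Marstrand's argument \cite{Kau} on many short blocks of scales, an idea we take from the local entropy averages of Hochman-Shmerkin \cite{HS}.
Projection theorems have been used to increase dimension in homogeneous dynamics before, for example in \cite{LM}.

\subsection*{Outline of the paper}
Section \ref{sec.pre} fixes notation and states the results we quote.
Section \ref{sec.HL} carries out the reduction from $H$ to $L$.
The conformal measure is built in Section \ref{sec.conf}, and the dimension of its leafwise measures is estimated in Section \ref{sec.dim}.
Section \ref{sec.proof} completes the proofs.

\section{Preliminaries}\label{sec.pre}
Throughout, $\Ga<G$ is Zariski dense and discrete.
We write $X\ll Y$ or $X=O(Y)$ if $X\le CY$ for a constant $C$.

\subsection*{The groups $H$ and $L$}
Let $G$ act on $\Mat_3(\R)$ by conjugation, written $g.r$, and use the Hilbert-Schmidt norm.
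Put
$$
r_0=\diag(0,0,1),\qquad \kappa(r)=\tr(r_0r)=r_{33},\qquad \cR=\Ga.r_0 .
$$
The orbit $G.r_0$ consists of the rank one idempotents $v\otimes f$, where $v$ is a vector, $f$ is a linear form and $f(v)=1$.
By Zariski density, $\cR$ is infinite and spans $\Mat_3(\R)$.
We have
\begin{equation}\label{eq.kappa}
\kappa(g.r_0)=g_{33}(g^{-1})_{33},\qquad \tr\big((g.r_0)(g'.r_0)\big)=\kappa(g^{-1}g'.r_0).
\end{equation}

Let $L$ be the identity component of the centralizer of $r_0$; it has index two in that centralizer.
We identify $L$ with $\GL_2^+(\R)$ by $l\mapsto(\det l)^{-1/3}\diag(l,1)$.
Thus $L=H\times Z$, where $Z$ is the group of positive scalars.
For every $C$, the set $\{g:\norm{g.r_0}\le C\}$ is contained in $BL$ for some compact $B\subset G$.
For $r=g.r_0$ we put $H_r=gHg^{-1}$.

A \emph{transvection} is an element $1+v\otimes f\ne1$ with $f(v)=0$.
Its \emph{flag} is $\R v\subset\ker f$.

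\begin{lem}\label{lem.generic}
If $r\in G.r_0$ and $\kappa(r)\ne1$, then $H$ and $H_r$ have no transvection in common, and they generate a Zariski dense subgroup of $G$.
\end{lem}
\begin{proof}
Write $r=v\otimes f$ and $r_0=v_0\otimes f_0$.
The pairing between $(v_0,v)$ and $(f_0,f)$ has determinant $1-\kappa(r)\neq0$.
A common transvection $1+v'\otimes f'$ would have $v'\in\ker f'=\R v_0+\R v$ and $f_0(v')=f(v')=0$, which is impossible.
The only nonzero proper $H$-invariant subspaces are $\R v_0$ and $\ker f_0$, and $H_r$ preserves neither.
A connected irreducible subgroup of $G$ containing a transvection is $G$ itself.
\end{proof}

\subsection*{Horospherical lattices}
\begin{thm}[\cite{Oh1,BO,BM}]\label{thm.horo}
If $\Ga$ contains a lattice of the unipotent radical of a proper parabolic subgroup of $G$, then $\Ga$ is a lattice.
\end{thm}

We also use Zassenhaus' lemma \cite[Ch.~VIII]{Rag}: there is a neighborhood of $1$ in $G$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup.

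\begin{lem}\label{lem.transv}
Suppose that $\Ga$ is not a lattice.
Then two transvections in a conjugate of $\Ga$ which are close enough to $1$ have the same flag.
\end{lem}
\begin{proof}
By Zassenhaus' lemma, the transvections $1+v\otimes f$ and $1+v'\otimes f'$ generate a nilpotent group.
If $f(v')$ and $f'(v)$ are both nonzero, they act on $\R v+\R v'$ as opposite unipotents, which is impossible.
If exactly one of these numbers vanishes, they generate a Zariski dense discrete subgroup, hence a lattice, of a maximal unipotent subgroup.
If both vanish and the flags differ, then $\R v=\R v'$ or $\R f=\R f'$, and they generate a lattice in the unipotent radical of a maximal parabolic subgroup.
The last two cases contradict Theorem \ref{thm.horo}.
\end{proof}

\subsection*{Conformal measures}
Let $\cO$ be the set of rank one nilpotent matrices $\xi$ with $\kappa(\xi)=1$.
It is closed in $\Mat_3(\R)$, and its elements are
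$$
\xi=(u,1)\otimes(-w,1),\qquad u\in\R^2,\quad w\in(\R^2)^*,\quad w(u)=1 .
$$
We write $\xi=(u,w)$, and think of $\xi$ as the flag formed by the point $u$ and the line $\{w=1\}$ in the affine chart $\R^2\subset\PP^2$.
For $g\in G$ put
$$
J(g,\xi)=\kappa(g.\xi)=\tr\big((g^{-1}.r_0)\xi\big),\qquad g\xi=\frac{g.\xi}{J(g,\xi)}\in\cO\quad\text{if }J(g,\xi)\ne0 .
$$
This is the usual action on flags.
For $l\in L$ we have $J(l,\cdot)=1$ and $l(u,w)=(lu,wl^{-1})$.
The group $H$ acts simply transitively on $\cO$.
The stabilizer in $L$ of the base point $\xi_0=(e_1,e_1^*)$ is the group of elements
$$
a_t=\diag(1,2^{-t}),\qquad t\in\R .
$$

\begin{dfn}
A Radon measure $\nu$ on $\cO$ is \emph{$\beta$-conformal} if
$$
\nu(\ga E)=\int_E|J(\ga,\xi)|^{-\beta}\,d\nu(\xi)
$$
for all $\ga\in\Ga$ and all Borel sets $E\subset\{J(\ga,\cdot)\ne0\}$.
\end{dfn}
This condition is preserved under vague limits.

\begin{lem}\label{lem.haar}
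The $L$-invariant measure $\nu_0$ on $\cO$ is $\beta$-conformal only for $\beta=2$.
\end{lem}
\begin{proof}
The cone of rank one nilpotent matrices $v\otimes f$ carries a $G$-invariant measure, induced by $\delta(f(v))\,dv\,df$.
It is homogeneous of degree $3-1=2$, so in the coordinates $s\xi$ it is a multiple of $|s|\,ds\,d\nu_0(\xi)$.
Hence $\nu_0$ is $2$-conformal.
If it is also $\beta$-conformal with $\beta\ne2$, then $J(\ga,\cdot)$ is constant on $\cO$ for each $\ga\in\Ga$.
Since $\cO$ spans $\mathfrak{sl}_3(\R)$, the matrix $\ga^{-1}.r_0-cr_0$ is then scalar for some $c$.
This forces $\ga^{-1}.r_0=r_0$, contrary to Zariski density.
\end{proof}

\subsection*{Leafwise measures and entropy}
For a Radon measure $\nu$ on $\cO$, let $\dim_\nu(\xi)$ be the lower local dimension at $\xi$ of the conditional measure of $\nu$ on the fiber of $(u,w)\mapsto w$ through $\xi$.
Local dimensions are unchanged almost everywhere by diffeomorphisms and by absolutely continuous changes of measure.
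Since $G$ maps fibers to fibers, we obtain:

\begin{lem}\label{lem.restrict}
If $\nu'\le C\nu$, then $\dim_{\nu'}=\dim_\nu$ holds $\nu'$-a.e.
If $\nu$ is $\beta$-conformal, then so is its restriction to $\{\dim_\nu>\delta\}$, for every $\delta$.
\end{lem}

Now suppose that $\Ga_L=\Ga\cap L$ is a lattice of $L$.
Then $\Ga_L\cap Z$ is infinite cyclic, and the projection $\Ga_0$ of $\Ga_L$ to $H$ is a lattice \cite[Ch.~VIII]{Rag}.
So $Y=\Ga_L\ba L$ is a circle bundle over $\Ga_0\ba H$, and the flow $a_t$ on $Y$ is an isometric extension of the geodesic flow.
Entropy will refer to the map $a_1$ and to logarithms in base $2$, so that its maximal value is $1$.

A $\Ga_L$-invariant Radon measure $\nu$ on $\cO=L/\{a_t\}$ lifts to the measure $d\nu\,dt$ on $L$.
This descends to an $a_t$-invariant Radon measure $m_\nu$ on $Y$, and $\nu\mapsto m_\nu$ is a homeomorphism for the vague topologies.
The unstable group of $a_1$ is the lower triangular unipotent subgroup of $H$.
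Its orbits in $L$ map onto the fibers of $(u,w)\mapsto w$.
So the leafwise measures of $m_\nu$ along it are the conditional measures used to define $\dim_\nu$.
The entropy formula \cite[Thm.~7.6]{EL} gives:

\begin{lem}\label{lem.ent}
Let $\lambda\le Cm_\nu$ be a finite $a_t$-invariant measure.
For $\lambda$-a.e.\ point $\Ga_Ll$, the entropy of its ergodic component is $\dim_\nu(l\xi_0)$.
\end{lem}
(In \cite{EL} the formula is stated for large balls in the leaf.
The rates for large and for small balls are the backward and forward Birkhoff averages of one nonnegative function, so they agree.)

\begin{lem}\label{lem.max}
If $m_i$ are $a_t$-invariant probability measures on $Y$ whose entropies tend to $1$, then $m_i$ converges to the $L$-invariant probability measure.
\end{lem}
\begin{proof}
Projection to $\Ga_0\ba H$ preserves entropy.
By \cite[Thm.~A]{EKP}, or by upper semicontinuity if $\Ga_0$ is cocompact, a vague limit of the projections with mass $c$ and normalized entropy $h$ satisfies $ch+(1-c)/2\ge1$.
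Thus $c=h=1$.
Every limit of $m_i$ is therefore a probability measure of entropy $1$.
By \cite[Thm.~7.9]{EL} it is invariant under the stable and unstable groups, which together with $a_t$ generate $L$.
\end{proof}

A point \emph{diverges on average} if its forward orbit spends asymptotic proportion zero of its time in every compact set.
By \cite[Thm.~1.3]{KP}, such points form a set of Hausdorff dimension at most $5/2$ in $\Ga_0\ba H$.
This set is a union of weak stable leaves, so:

\begin{lem}\label{lem.div}
The points of an unstable leaf in $Y$ which diverge on average form a set of Hausdorff dimension at most $1/2$.
\end{lem}

\section{From lattices of $H$ to lattices of $L$}\label{sec.HL}
In this section we assume that $\Ga$ is not a lattice and that $\Ga_H=\Ga\cap H$ is a lattice of $H$.
The first lemma is trivial if $\Ga_H$ is cocompact.

\begin{lem}\label{lem.thickH}
For every $C$ there is a compact set $B\subset H$ with the following property.
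If $r\in\cR$, $\kappa(r)\ne1$, $l\in L$ and $\norm{l^{-1}.r}\le C$, then $l\in\Ga_HBZ$.
\end{lem}
\begin{proof}
Otherwise there are such $r_i,l_i$ for which the image of $l_i$ in $\Ga_H\ba H$ leaves every compact set.
Then $\Ga_i=l_i^{-1}\Ga l_i$ contains transvections $s_i\in H$ tending to $1$.

Put $r_i'=l_i^{-1}.r_i$.
The group $\Ga_i$ also contains a lattice $\Delta_i$ of $H_{r_i'}$.
It has the form $g_ic_i^{-1}\Ga_Hc_ig_i^{-1}$, with $g_i\in G$ bounded and $c_i\in H$.
After passing to a subsequence, $\Ga_Hc_i$ either diverges or stays bounded.

In the first case, $\Delta_i$ contains transvections tending to $1$.
By Lemma \ref{lem.transv} they have the same flag as $s_i$, so $s_i\in H\cap H_{r_i'}$.
This contradicts Lemma \ref{lem.generic}, because $\kappa(r_i')=\kappa(r_i)\ne1$.

In the second case, $\Delta_i$ is generated by elements of a fixed compact set.
The conjugates of $s_i$ by these generators tend to $1$, so by Lemma \ref{lem.transv} the group $\Delta_i$ fixes the flag of $s_i$.
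By Borel density so does $H_{r_i'}$.
But $H$ fixes no flag.
\end{proof}

\begin{lem}\label{lem.finite}
For every $C$, the set of numbers $\kappa(\ga.r_0)$, where $\ga\in\Ga$ and $|\ga_{33}|,|(\ga^{-1})_{33}|\le C$, is finite.
\end{lem}
\begin{proof}
Consider such a $\ga$ with $\kappa=\kappa(\ga.r_0)\ne1$.
Write $\ga e_3=(u,\ga_{33})$ and $e_3^*\ga^{-1}=(w,(\ga^{-1})_{33})$, so that $w(u)=1-\kappa\ne0$.
There is $h\in H$ with $h^{-1}u=e_1$ and $wh=(1-\kappa)e_1^*$.
Then $h^{-1}\ga e_3$ and $e_3^*\ga^{-1}h$ are bounded in terms of $C$.
Since $H$ is the stabilizer of the pair $(e_3,e_3^*)$, it follows that $\ga=hgh'$ with $g$ bounded and $h'\in H$.

Apply Lemma \ref{lem.thickH} to $(\ga.r_0,h)$ and to $(\ga^{-1}.r_0,h'^{-1})$.
It shows that $\Ga_H\ga\Ga_H$ meets a compact set depending only on $C$.
There are finitely many such double cosets, and $\kappa$ is constant on each.
\end{proof}

\begin{prop}\label{prop.period}
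There is a Zariski dense subgroup $\Ga'<\Ga$ which contains $\Ga_H$ and is normalized by a nontrivial element of $Z$.
\end{prop}
\begin{proof}
Choose $\ga\in\Ga$ with $\kappa(\ga.r_0)\notin\{0,1\}$.
Put $\Ga_1=\ga\Ga_H\ga^{-1}$ and $\Ga'=\langle\Ga_H,\Ga_1\rangle$.
By Lemma \ref{lem.generic}, $\Ga'$ is Zariski dense.

The matrix $\ga.r_0$ is a multiple of $(u,1)\otimes(-w,1)$ for some $u,w$ with $w(u)\ne0$.
Let $b_t\in L$ fix $u$ and multiply $\ker w$ by $2^t$.
This one-parameter group centralizes $r_0$ and $\ga.r_0$, so it lies in $L\cap\ga L\ga^{-1}$.
Apply Lemma \ref{lem.thickH} to $(\ga.r_0,b_i)$ and to $(\ga^{-1}.r_0,\ga^{-1}b_i\ga)$, for $i\in\mathbb N$.
We obtain $\delta_i\in\Ga_H$ and $\delta_i'\in\Ga_1$ with
$$
\delta_ib_i\in BZ,\qquad \delta_i'b_i\in\ga BZ\ga^{-1}.
$$
Define a representation $\rho_i$ of the abstract free product $\Ga_H*\Ga_1$ by
$$
\rho_i(\delta)=(\delta_ib_i)^{-1}\delta(\delta_ib_i)\quad(\delta\in\Ga_H),\qquad
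\rho_i(\delta)=(\delta_i'b_i)^{-1}\delta(\delta_i'b_i)\quad(\delta\in\Ga_1).
$$
Its image is $b_i^{-1}\Ga'b_i$.
Along a subsequence, $\rho_i$ converges to a representation $\rho$.
The image of $\rho$ contains lattices of $H$ and of $\ga H\ga^{-1}$, so it is Zariski dense.
Conjugation by $b_i$ does not change $(3,3)$-entries.
By Lemma \ref{lem.finite}, for every word $\omega$ we therefore have
\begin{equation}\label{eq.stable}
\kappa(\rho_i(\omega).r_0)=\kappa(\rho(\omega).r_0)\qquad\text{for all large }i .
\end{equation}

Choose words $\omega_1,\dots,\omega_9$ such that the matrices $\rho(\omega_k).r_0$ form a basis of $\Mat_3(\R)$.
Let $\Phi_i$ be the linear map sending $\rho(\omega_k).r_0$ to $\rho_i(\omega_k).r_0$, so that $\Phi_i\to\mathrm{Id}$.
Apply \eqref{eq.stable} to the words $\omega_k^{-1}\omega\,\omega_{k'}$, where $\omega$ is trivial or belongs to a fixed finite generating set.
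By \eqref{eq.kappa}, for large $i$ the map $\Phi_i$ preserves the trace form and satisfies $\Phi_i^{-1}\Ad(\rho_i)\Phi_i=\Ad(\rho)$.
By Zariski density, $\Phi_i$ normalizes $\Ad(G)$.
The induced automorphism of $G$ tends to the identity, so it is inner.
Hence $\rho_i=c_i\rho c_i^{-1}$ with $c_i\to1$.
As $\rho_i(\Ga_H)$ and $\rho(\Ga_H)$ are lattices of $H$, the element $c_i$ normalizes $H$.
So $c_i\in L$ for large $i$.

Put $x_i=\delta_ib_ic_i\in L$.
Conjugation by $x_i$ maps the image of $\rho$ onto $\Ga'$, and maps $\rho(\delta)$ to $\delta$ for $\delta\in\Ga_H$.
Thus $z=x_ix_j^{-1}$ normalizes $\Ga'$ and centralizes $\Ga_H$, so $z\in Z$.
Its determinant in $\GL_2^+(\R)$ is $2^{i-j}\det(c_ic_j^{-1})$, which is not $1$ if $i$ is much larger than $j$.
\end{proof}

\section{A conformal measure of exponent between one and two}\label{sec.conf}
In this section and the next, we assume that $\Ga$ is not a lattice and that $\Ga_L=\Ga\cap L$ is a lattice of $L$.
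Let $z$ generate $\Ga_L\cap Z$.

\subsection*{Separation}
Again, the first lemma is trivial if $\Ga_L$ is cocompact.

\begin{lem}\label{lem.thickL}
For every $C$ there is a compact set $B\subset L$ with the following property.
If $r\in\cR$, $r\ne r_0$, $l\in L$ and $\norm{l^{-1}.r}\le C$, then $l\in\Ga_LB$.
\end{lem}
\begin{proof}
Otherwise there are such $r_i,l_i$ with $\Ga_Ll_i$ going out a cusp of $Y$.
Let $\Ga_i=l_i^{-1}\Ga l_i$.
It contains $z$, which is a linear combination of $1$ and $r_0$.
It also contains the same linear combination $z_i$ of $1$ and $l_i^{-1}.r_i$.
The elements $z_i$ are bounded, conjugate to $z$, and different from $z$.

The group $\Ga_i\cap L$ has elements whose $H$-components are transvections tending to $1$.
Multiply suitable powers of these by powers of $z$, using Dirichlet's approximation theorem.
This gives elements $s_iy_i\in\Ga_i$, where $s_i\in H$ is a transvection, $y_i\in Z$, and $s_i,y_i\to1$.
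Fix a large $i$.

Suppose that $y_i\ne1$.
By Zassenhaus' lemma, $s_iy_i$ and its conjugate by $z_i$ lie in a connected nilpotent algebraic group.
Semisimple elements of such a group are central.
Taking Jordan components, we see that $z_i.r_0$ commutes with $s_i$ and with $r_0$.
The only rank one idempotent with this property is $r_0$.
So $z_i$ centralizes $r_0$, and $z_i\in L$ because its eigenvalues are positive.
Its $H$-component is a bounded element of $l_i^{-1}\Ga_0l_i$.
Since $l_i$ is deep in a cusp, this component is unipotent up to sign.
It is also diagonalizable with positive eigenvalues, hence trivial.
Thus $z_i\in Z$ and $z_i=z$, a contradiction.

Suppose that $y_i=1$.
By Lemma \ref{lem.transv}, $z_i$ fixes the flag of $s_i$.
So it normalizes the one-parameter group through $s_i$, and it centralizes this group because $\Ga_i$ is discrete.
Let $P$ be the stabilizer of the flag and $U$ its unipotent radical.
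Both $z$ and $z_i$ lie in $P$, centralize the center $[U,U]$ of $U$, and have the same eigenvalues.
Hence they have the same image in $P/U$, and $x=z^{-1}z_i$ is a nontrivial element of $U\cap\Ga_i$.
Moreover $x\notin[U,U]$, since $z_i$ is semisimple.

Now $z$ acts on $U/[U,U]$ with two distinct eigenvalues.
If the image of $x$ is not an eigenvector, then $x$ and $zxz^{-1}$ generate a lattice of $U$.
If it is an eigenvector, then $x$ and $s_i$ generate a lattice in the unipotent radical of a maximal parabolic subgroup.
Both cases contradict Theorem \ref{thm.horo}.
\end{proof}

\begin{lem}\label{lem.E}
For every $C$, the function $E_C(x)=\#\{r\in\cR:\norm{x^{-1}.r}\le C\}$ is bounded and integrable on $\Ga\ba G$.
\end{lem}
\begin{proof}
Let $r=\ga.r_0\ne r_0$ have norm at most $C$.
Write $\ga=gl$ with $g$ bounded and $l\in L$.
Lemma \ref{lem.thickL}, applied to $(\ga^{-1}.r_0,l^{-1})$, shows that $\ga\Ga_L$ meets a compact set depending only on $C$.
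So bounded subsets of $\cR$ are finite, and $E_C$ is bounded on compact sets.

Suppose that $E_C(x)\ge2$.
After translating $x$ by $\Ga$, we may assume that $r_0$ is one of the idempotents counted.
Then $x=lg$ with $l\in L$ and $g$ bounded.
Applying Lemma \ref{lem.thickL} to another one shows that $\Ga x$ lies in a fixed compact set.
Hence $E_C$ is bounded.
Its integral is at most the volume of $\Ga_L\ba LB$ for some compact $B\subset G$, which is finite.
\end{proof}

\begin{lem}\label{lem.count}
Let $X\ge1$.
\begin{enumerate}
\item A ball of radius $1/X$ in $\PP^2$ contains the images of $O(1)$ elements of $\cR$ of norm at most $X$.
\item The number of elements of $\cR$ of norm at most $X$ is $O(X^{7/4})$.
\end{enumerate}
\end{lem}
\begin{proof}
Let the ball have center $[ke_1]$ with $k\in\SO(3)$, and let $x\in G$ be the scalar multiple of $k\diag(X,1,1)$ of determinant one.
If $r$ is as in (1), then $k^{-1}.r=v\otimes f$ with
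$$
v=(1,O(1/X),O(1/X)),\qquad \norm f\ll X,\qquad f(v)=1 .
$$
Thus $f(e_1)=O(1)$ and $\norm{x^{-1}.r}\ll1$.
So (1) follows from Lemma \ref{lem.E}.

The same computation bounds the number in (2) by a constant times $\int_{B_X}E_C(x)\,dx$.
Here $C$ is a constant and $B_X=\{x:\norm x\norm{x^{-1}}\le CX\}$.
Let $\varphi$ be the indicator function of the image in $\Ga\ba G$ of a compact bi-$\SO(3)$-invariant neighborhood of $1$.
Then
$$
\int_{B_X}E_C(x)\,dx\ll\int_{B_{C'X}}\langle x\cdot E_C,\varphi\rangle\,dx .
$$
Both $E_C$ and $\varphi$ are $\SO(3)$-invariant vectors in $L^2(\Ga\ba G)$, which has no nonzero $G$-invariant vectors.
By \cite{Oh2}, their matrix coefficient is $O((\norm x\norm{x^{-1}})^{-1/3})$.
The volume of $B_X$ is $O(X^{2+\e})$ for every $\e>0$, and (2) follows.
\end{proof}

\subsection*{Construction of the measure}
Let $r\in\cR$ with $|\kappa(r)|\ge2$.
We can write $r=\kappa(r)\,(u,1)\otimes(-w,1)$ with $w(u)=1-1/\kappa(r)$.
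Put
$$
u(r)=u,\qquad \xi(r)=(u,w/w(u))\in\cO .
$$
The map $r\mapsto\xi(r)$ is $\Ga_L$-equivariant, and
\begin{equation}\label{eq.near}
\norm{r/\kappa(r)-\xi(r)}\le\norm{\xi(r)}/|\kappa(r)| .
\end{equation}

Every geodesic on a hyperbolic surface of finite area meets a fixed compact set.
So there is a compact set $Q_0\subset\cO$ whose interior meets every $\Ga_L$-orbit.
Every compact subset of $\cO$ is covered by finitely many $\Ga_L$-translates of $Q_0$.
For $k\ge1$ put
$$
N_k=\#\{r\in\cR:\xi(r)\in Q_0,\ 2^k\le|\kappa(r)|<2^{k+1}\},\qquad \beta=\limsup_{k\to\infty}\frac{\log_2N_k}k .
$$
The set $\cR$ is unbounded and spans $\Mat_3(\R)$, so $\kappa$ is unbounded on $\cR$ by \eqref{eq.kappa}.
Together with Lemma \ref{lem.count}, this gives $0\le\beta\le7/4$.

For $n\ge10$ choose $k_n\ge n^3$ such that
$$
N_{k_n}\ge2^{\beta k_n-k_n/n^2},\qquad N_k\le2^{\beta k+\max(k,k_n)/n^2}\quad\text{for all }k .
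$$
Writing $s=\log_2|\kappa(r)|$, define
$$
W_n(r)=c_n2^{-\beta s-|s-k_n|/n},\qquad \nu_n=\sum_{r\in\cR,\ |\kappa(r)|\ge2}W_n(r)\,\delta_{\xi(r)},
$$
where $c_n$ is chosen so that $\nu_n(Q_0)=1$.
The measures $\nu_n$ are $\Ga_L$-invariant, and uniformly bounded on compact sets.

The lower bound on $N_{k_n}$ gives $c_n\ll2^{k_n/n^2}$.
So the elements counted by $N_k$ have total weight $O(2^{2k_n/n^2-|k-k_n|/(2n)})$.
Put
$$
T_n=\lceil k_n+8k_n/n\rceil,\qquad \cR_n=\{r\in\cR:k_n-8k_n/n\le\log_2|\kappa(r)|\le T_n\}.
$$
The elements outside $\cR_n$ contribute $O(n2^{-2k_n/n^2})=o(1)$ to the $\nu_n$-mass of any fixed compact set.
Moreover,
\begin{equation}\label{eq.atom}
W_n(r)\le2^{-(\beta-o(1))T_n}\qquad\text{uniformly for }r\in\cR_n .
\end{equation}
We pass to a subsequence along which $\nu_n$ converges vaguely to a measure $\nu$.
Note that $\nu(Q_0)\ge1$.

\begin{prop}\label{prop.conf}
The measure $\nu$ is $\beta$-conformal, and $1<\beta<2$.
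\end{prop}
\begin{proof}
Fix $\ga\in\Ga$.
Let $r\in\cR_n$ be such that $\xi(r)$ lies in a fixed compact subset of $\{J(\ga,\cdot)\ne0\}$.
By \eqref{eq.near} we have $\kappa(\ga.r)/\kappa(r)=J(\ga,\xi(r))+o(1)$.
Therefore, uniformly in $r$,
\begin{equation}\label{eq.move}
\xi(\ga.r)=\ga\xi(r)+o(1),\qquad W_n(\ga.r)=\big(|J(\ga,\xi(r))|^{-\beta}+o(1)\big)W_n(r).
\end{equation}
In the limit this gives $\nu(\ga E)\ge\int_E|J(\ga,\cdot)|^{-\beta}d\nu$.
The same inequality for $\ga^{-1}$ shows that equality holds.

It remains to prove $\beta>1$.
Since $\cR$ spans $\Mat_3(\R)$, there are $\ga_1,\dots,\ga_9\in\Ga$ and $c>0$ such that the sets $\cO_i=\{\xi:|J(\ga_i,\xi)|\ge c\norm\xi\}$ cover $\cO$.
Each $\ga_i\cO_i$ is bounded, so
$$
\int_\cO\norm\xi^{-\beta}d\nu\ll\sum_i\int_{\cO_i}|J(\ga_i,\xi)|^{-\beta}d\nu=\sum_i\nu(\ga_i\cO_i)<\infty .
$$
Lift each $h\in\Ga_0$ to an element $l_h\in\Ga_L$ with bounded $Z$-component.
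The sets $l_hQ_0$ have bounded overlap, each has measure $\nu(Q_0)$, and $\norm\xi\ll\norm h^2$ on $l_hQ_0$.
Hence $\sum_{h\in\Ga_0}\norm h^{-2\beta}<\infty$.
As $\Ga_0$ is a lattice of $\SL_2(\R)$, this series diverges for $\beta\le1$.
\end{proof}

\section{The dimension of the leafwise measures}\label{sec.dim}
We keep the assumptions and notation of Section \ref{sec.conf}.
The main step of the paper is the following proposition.

\begin{prop}\label{prop.dim}
For every $\delta<1$, the set $\{\dim_\nu>\delta\}$ has positive $\nu$-measure.
\end{prop}

\subsection*{Two lemmas in the plane}
Let $\mu$ be a compactly supported probability measure on $\R^2$.
Let $D_j(x)$ be the dyadic square of side $2^{-j}$ containing $x$, and put
$$
I_j(x)=\log_2\frac{\mu(D_j(x))}{\mu(D_{j+1}(x))}.
$$
Fix an arc $\mathcal A$ of directions and an integer $q\ge1$.
Let $\Theta$ be a maximal $2^{-q}$-separated subset of $\mathcal A$.
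For a direction $\theta$, let $S_j^\theta(x)$ be the $10\cdot2^{-j-q}$-neighborhood of the line through $x$ in direction $\theta$.
Define two functions with values in $[0,q]$:
\begin{align*}
\tau_j^\theta(x)&=\min\Big(q,\ \log_2\frac{\mu(D_j(x))}{\mu(D_j(x)\cap S_j^\theta(x))}\Big),\\
\phi_j(x)&=\min_{0\le k\le q}\big(q-k+I_j(x)+\dots+I_{j+k-1}(x)\big).
\end{align*}
The first measures how much $\mu$ spreads out under projection along $\theta$, over a block of $q$ scales.
The second is the value that Marstrand's theorem predicts for it.

\begin{lem}\label{lem.mars}
There is a constant $C$, depending only on $\mathcal A$, such that for all $j$,
$$
\int\Big(\phi_j-\avg_{\theta\in\Theta}\tau_j^\theta\Big)^+d\mu\le\log_2(Cq).
$$
\end{lem}
\begin{proof}
A point $y\in D_j(x)$ lies in $S_j^\theta(x)$ for a proportion $O(2^{-j-q}/|x-y|)$ of the directions in $\Theta$.
Put $p_i(x)=\mu(B(x,2^{1-i}))/\mu(D_i(x))$.
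Splitting according to the size of $|x-y|$, we get
$$
\avg_{\theta\in\Theta}2^{-\tau_j^\theta(x)}\ll\sum_{k=0}^q2^{k-q}\,\frac{\mu(B(x,2^{1-j-k}))}{\mu(D_j(x))}\le2^{-\phi_j(x)}\sum_{k=0}^qp_{j+k}(x).
$$
The term $k=0$ accounts for the truncation at $q$.
We have $p_i\ge1$.
Also $\int p_i\,d\mu\le25$, since $B(x,2^{1-i})$ lies in the $25$ squares centered at $D_i(x)$.
Take logarithms and apply Jensen's inequality, first in $\theta$ and then in $x$.
\end{proof}

For a multiple $K$ of $q$, put
$$
\bar\tau_j^\theta=\frac1K\big(\tau_j^\theta+\tau_{j+q}^\theta+\dots+\tau_{j+K-q}^\theta\big)\in[0,1],
$$
and define $\bar\phi_j$ from the $\phi_i$ in the same way.

\begin{lem}\label{lem.strip}
Let $D$ be a dyadic square of side $2^{-j}$.
Let $S$ be the $2^{-j-K}$-neighborhood of a line whose direction is within $2^{-q}$ of $\theta$.
Then
$$
\int_{D\cap S}2^{K\bar\tau_j^\theta}\,d\mu\le\mu(D).
$$
\end{lem}
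\begin{proof}
We use induction on $K/q$, with $K\bar\tau^\theta_j=0$ when $K=0$.
Let $D^S$ be the union of the dyadic squares $D'\subset D$ of side $2^{-j-q}$ which meet $S$.
We may assume that $\mu(D^S)>0$.
For $x\in D\cap S$ we have $D^S\subset S_j^\theta(x)$, and hence $2^{\tau_j^\theta(x)}\le\mu(D)/\mu(D^S)$.
Apply the induction hypothesis to each $D'$, with $j+q$ and $K-q$ in place of $j$ and $K$.
The integral is then at most $\frac{\mu(D)}{\mu(D^S)}\sum_{D'}\mu(D')=\mu(D)$.
\end{proof}

\subsection*{Setting up the proof of Proposition \ref{prop.dim}}
Suppose that $\dim_\nu\le\delta$ almost everywhere, for some $0\le\delta<1$.
Let $Q\subset\cO$ be a small compact neighborhood of a point in the support of $\nu$.
We take it so small that some closed arc $\mathcal A$ contains none of the directions $\R u$ and $\ker w$, for $(u,w)\in Q$.

Choose $r$ at random among the elements of $\cR_n$ with $\xi(r)\in Q$, with probability proportional to $W_n(r)$.
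Since $\liminf\nu_n(Q)>0$, this probability is $O(W_n(r))$.
Independently, choose $t$ uniformly in $[0,T_n)$, and put $j=\lfloor t\rfloor$ and $x=u(r)$.
We write $\Prob_n$ and $\E_n$ for probability and expectation.
We use the notation of the previous subsection for the law $\mu_n$ of $x$, and abbreviate $\bar\tau^\theta=\bar\tau_j^\theta(x)$.

We have $\norm r\ll2^{T_n}$ by \eqref{eq.near}.
By Lemma \ref{lem.count}(1) and \eqref{eq.atom}, every dyadic square of side $2^{-T_n}$ has $\mu_n$-measure at most $2^{-(\beta-o(1))T_n}$.
The sum of the $I_j$ telescopes, and the $\mu_n$ are supported in a fixed bounded set.
Therefore
\begin{equation}\label{eq.info}
\E_n\,I_j(x)\ge\beta-o(1).
\end{equation}

Define a function on $[0,1]$ by
$$
F(\tau)=\max\Big(\tau,\ 2-\frac{2(1-\tau)}{1-\delta}\Big).
$$
It is convex, increasing and Lipschitz, and it satisfies
\begin{equation}\label{eq.F}
\tau\le F(\tau)\le2\tau,\qquad F(1)=2,\qquad F(\delta)=\delta .
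\end{equation}
We will bound the expectation of $F(\bar\tau^\theta)$ from below by about $\beta$, and from above by about $1$.
We pass to subsequences of $n$ freely.

\subsection*{The lower bound}
\begin{lem}\label{lem.lower}
For every $\e>0$ there is $q$ such that, for every positive multiple $K$ of $q$,
$$
\liminf_{n\to\infty}\ \avg_{\theta\in\Theta}\E_nF(\bar\tau^\theta)\ge\beta-\e .
$$
\end{lem}
\begin{proof}
A dyadic square has $4^k$ descendants $k$ generations later.
Hence
$$
\Prob_n\big(I_j(x)+\dots+I_{j+k-1}(x)>2k+s\big)\le2^{-s}\qquad(s\ge0).
$$
So along a subsequence, the sequence $(I_{j+k}(x))_{k\ge0}$ converges in law to a sequence $(I_k)_{k\ge0}$.
The limit is stationary because $T_n\to\infty$.
By \eqref{eq.info} and uniform integrability, $\E I_0\ge\beta$.
By the ergodic theorem, the averages $(I_0+\dots+I_{k-1})/k$ converge almost surely to a shift invariant variable $d$ with $\E d\ge\beta$.
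The tail bound above gives $d\le2$.
Hence $F(\min(1,d))\ge d$ by \eqref{eq.F}.

Define $\phi_0$ and $\bar\phi_0$ from the limit sequence by the same formulas as before.
As $q\to\infty$, the variable $\phi_0/q$ converges to $\min(1,d)$ almost surely, and hence in $L^1$.
By stationarity and the invariance of $d$,
$$
\E|\bar\phi_0-\min(1,d)|\le\E|\phi_0/q-\min(1,d)|\qquad\text{for every }K .
$$
So for large $q$ and all $K$ we have $\lim_n\E_nF(\bar\phi_j(x))=\E F(\bar\phi_0)\ge\beta-\e/2$.

Finally, if $\ell$ is a Lipschitz constant for $F$, then convexity and monotonicity give
$$
\avg_\theta F(\bar\tau^\theta)\ge F\big(\avg_\theta\bar\tau^\theta\big)\ge F(\bar\phi_j(x))-\ell\,\big(\bar\phi_j(x)-\avg_\theta\bar\tau^\theta\big)^+ .
$$
By Lemma \ref{lem.mars}, the last term has expectation at most $\ell\log_2(Cq)/q$.
This is less than $\e/2$ for large $q$.
\end{proof}

\subsection*{The upper bound}
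\begin{lem}\label{lem.upper}
Fix $q$ and $\theta\in\Theta$.
Along a subsequence of $n$,
$$
\limsup_{K\to\infty}\ \limsup_{n\to\infty}\ \E_nF(\bar\tau^\theta)\le1 .
$$
\end{lem}
\begin{proof}
Implied constants may depend on $q$ and $\theta$, but not on $K$ or $n$.

\smallskip
\emph{Step 1: a center of projection.}
Take $r_1=(u_1,*)\otimes(w_1,*)\in\cR$ with $\kappa(r_1)\ne1$, so that $w_1(u_1)\neq0$.
The pairs of fixed points of hyperbolic elements of $\Ga_0$ are dense in $\PP^1\times\PP^1$.
Choose such an element $h$ whose attracting direction $\theta'\in\mathcal A$ is within $2^{-q-1}$ of $\theta$, and whose repelling direction is neither $\R u_1$ nor $\ker w_1$.
Lift $h^k$ to $l_k\in\Ga_L$ with bounded $Z$-component.

As $k\to\infty$, the matrices $l_k.r_1$ converge projectively to $(u',0)\otimes(w',0)$, where $\R u'=\ker w'=\theta'$.
The trace of this limit against $(u,w)\in Q$ is $-w'(u)w(u')$, which is nonzero by the choice of $\mathcal A$.
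Fix a large $k$, and choose $\ga\in\Ga$ with $\ga^{-1}.r_0=l_k.r_1$.
Let $p\in\PP^2$ be the image of this idempotent; it is close to the point at infinity in direction $\theta'$.
Then $J(\ga,\cdot)$ does not vanish on $Q$.
Also, for $(u,w)\in Q$, the line joining $p$ to $u$ has direction within $2^{-q}$ of $\theta$.

\smallskip
\emph{Step 2: a limit measure.}
Let $l(r)\in H$ be defined by $l(r)\xi_0=\xi(\ga.r)$.
By \eqref{eq.move}, for large $n$ these elements lie in a fixed compact set, and $W_n(r)\ll W_n(\ga.r)$.
Let $\lambda_n$ be the law of
$$
y=\Ga_Ll(r)a_t\in Y .
$$
Conditioned on $j=0$, the law of $y$ is at most $Cm_{\nu_n}$.
Since $m_{\nu_n}$ is invariant under the flow, $\lambda_n\le Cm_{\nu_n}$.
Along a subsequence, $\lambda_n$ converges vaguely to an $a_t$-invariant measure $\lambda\le Cm_\nu$ of mass at most one.
By Lemma \ref{lem.ent}, almost all its ergodic components have entropy at most $\delta$.

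\smallskip
\emph{Step 3: from coverings to bounds on $\bar\tau^\theta$.}
Let $o(r,s)=l(r)a_s\cdot\sqrt{-1}$, a point of the upper half plane.
Scale the hyperbolic metric so that these geodesics have unit speed in $s$.
The geodesic $o(r,\cdot)$ starts in a fixed bounded set and ends at the direction $\R u(\ga.r)$.
This direction records, in a bi-Lipschitz way, the line joining $p$ to $u(r)$.
Let $D$ be a dyadic square of side $2^{-j}$, and consider the pairs $(r,t)$ with $u(r)\in D$ and $\lfloor t\rfloor=j$.
We obtain:
\begin{itemize}
\item all the points $o(r,t)$ lie in a ball $B_D$ of radius $O(1)$;
\item if $o(r,t+K)$ lies in a given unit ball, then $u(r)$ lies in one of $O(1)$ strips of the kind considered in Lemma \ref{lem.strip}.
\end{itemize}
Say that an event $\mathcal E$ is \emph{$M$-small} if, for every $j$ and $D$, the points $o(r,t+K)$ coming from those pairs which lie in $\mathcal E$ can be covered by $M$ unit balls.
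For such an event, Lemma \ref{lem.strip} and Markov's inequality give, for every $\e>0$,
\begin{equation}\label{eq.small}
\Prob_n\big(\mathcal E\cap\{K\bar\tau^\theta>\log_2M+\e K\}\big)\ll2^{-\e K}.
\end{equation}

\smallskip
\emph{Step 4: the cusps.}
Fix a $\Ga_0$-invariant family of disjoint open horoballs with cocompact complement; it is empty if $\Ga_0$ is cocompact.
Let $\hgt$ be the distance to the complement, and put
$$
\Delta=\frac{\hgt o(r,t+K)-\hgt o(r,t)}K\in[-1,1].
$$
The function $\hgt$ is nonnegative, and $\hgt o(r,s)\le s+O(1)$.
Integrating over $t$ gives, for fixed $K$,
\begin{equation}\label{eq.drift}
\liminf_{n\to\infty}\E_n\Delta\ge0 .
\end{equation}

Let $\mathcal C$ be the event that $o(r,s)$ stays in a horoball for all $s\in[t,t+K]$.
Only $O(1)$ horoballs meet $B_D$.
Fix one of them and an integer $b\in[-K,K]$.
Consider the points within $K+O(1)$ of $B_D$ which lie deeper in this horoball than $B_D$ by at least $b-O(1)$.
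A computation of area in the upper half plane shows that they are covered by $O(2^{(K-b)/2})$ unit balls.
So $\mathcal C\cap\{\lfloor K\Delta\rfloor=b\}$ is $O(2^{(K-b)/2})$-small.

Fix $0<\e<1/2$, and sum \eqref{eq.small} over $b$.
For large $K$, outside an event of probability $O(K2^{-\e K})$, we get by \eqref{eq.F}
\begin{equation}\label{eq.cusp}
F(\bar\tau^\theta)\le2\bar\tau^\theta\le1-\Delta+4\e\qquad\text{on }\mathcal C .
\end{equation}

\smallskip
\emph{Step 5: the compact part.}
Here we use Katok's covering argument \cite{Ka}.
Give $L$ a left invariant Riemannian metric, and let $c\ge1$ be a Lipschitz constant for right multiplication by $a_1$.
Choose a finite partition of $Y$ with $\lambda$-null boundaries, as follows.
One piece $P_\infty$, possibly empty, has bounded complement and $\lambda(P_\infty)<\e^2$.
The other pieces have diameter less than $\eta\le1$.
We take $\eta$ so small that a subset of $L$ of diameter $c\eta$ meets at most one lift of each of them.

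Consider the itineraries of points with respect to this partition at times $0,\dots,K$.
Let $\Omega$ be the union of those cylinder sets which
\begin{itemize}
\item have $\lambda$-measure at least $2^{-(\delta+\e)K}$, and
\item use $P_\infty$ at most $\e K$ times, and not at time $0$ or $K$.
\end{itemize}
There are at most $2^{(\delta+\e)K}$ such cylinders.
The Shannon-McMillan-Breiman theorem, Step 2 and Markov's inequality give $\lambda(Y\setminus\Omega)\le3\e$ for large $K$.

Fix one of these cylinders and a square $D$.
Modulo $\langle z\rangle$, the elements $l\in L$ with $l\cdot\sqrt{-1}\in B_D$ are covered by $O_\eta(1)$ sets of diameter $\eta$.
Follow those $l$ which project into the cylinder for $K$ steps.
At each step, a set of diameter $\eta$ becomes a set of diameter at most $c\eta$.
If the next symbol is not $P_\infty$, the part with that symbol lies in a single lift, and again has diameter at most $\eta$.
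If it is $P_\infty$, we cut the set into at most $C_0$ sets of diameter $\eta$, where $C_0$ is an absolute constant.

Thus the event $\{y\in\Omega\}$ is $O_\eta(2^{(\delta+\e)K}C_0^{\e K})$-small.
On this event $\Delta=O_\e(1/K)$, because $y$ and $ya_K$ avoid $P_\infty$.
By \eqref{eq.small} and \eqref{eq.F}, for large $K$ and outside an event of probability $O(2^{-\e K})$,
\begin{equation}\label{eq.compact}
F(\bar\tau^\theta)\le\delta+C_1\e\le1-\Delta+C_1\e\qquad\text{on }\{y\in\Omega\},
\end{equation}
where $C_1$ depends only on $\delta$.

\smallskip
\emph{Step 6: conclusion.}
Outside $\mathcal C$, the point $y$ lies in a compact set depending only on $K$.
Since $\lambda_n\to\lambda$ and $\Omega$ has $\lambda$-null boundary, the probability that neither $\mathcal C$ nor $y\in\Omega$ holds is at most $3\e+o(1)$ as $n\to\infty$.
On the exceptional events we use $F\le2$ and $1-\Delta\ge0$.
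Combining \eqref{eq.drift}, \eqref{eq.cusp} and \eqref{eq.compact}, we obtain for all large $K$
$$
\limsup_{n\to\infty}\E_nF(\bar\tau^\theta)\le1+(C_1+12)\e .
$$
As $\e$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.dim}]
By Proposition \ref{prop.conf} we can take $\e=(\beta-1)/2>0$ in Lemma \ref{lem.lower}.
For the resulting $q$, the set $\Theta$ is finite, so Lemma \ref{lem.upper} holds for all $\theta\in\Theta$ along one subsequence.
The two lemmas give $\beta-\e\le1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}
We first treat lattices of $L$.

\begin{thm}\label{thm.L}
If $\Ga<G$ is Zariski dense and discrete, and $\Ga\cap L$ is a lattice of $L$, then $\Ga$ is a lattice of $G$.
\end{thm}
\begin{proof}
Suppose not, and let $\nu$ and $\beta$ be as in Proposition \ref{prop.conf}.
For $0<\e<1/2$, let $\nu_\e$ be the restriction of $\nu$ to $\{\dim_\nu>1-\e\}$, and put $m_\e=m_{\nu_\e}$.
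By Proposition \ref{prop.dim} and Lemma \ref{lem.restrict}, $\nu_\e$ is nonzero and $\beta$-conformal, and $\dim_{\nu_\e}>1-\e$ almost everywhere.

We claim that $m_\e$ is finite for small $\e$.
Its leafwise measures have lower local dimension greater than $1/2$.
By Lemma \ref{lem.div}, $m_\e$-almost no point diverges on average.
For a compact set $B\subset Y$, the frequency of visits to $B$ exists almost everywhere, is invariant, and has integral at most $m_\e(B)$.
So, up to a null set, $Y$ is an increasing union of invariant sets of finite measure.
By Lemma \ref{lem.ent}, the normalized restriction of $m_\e$ to each of them has entropy at least $1-\e$.
By Lemma \ref{lem.max}, there is a compact set $B_0$ which has mass at least $1/2$ for every invariant probability measure of entropy close enough to $1$.
Hence $m_\e(Y)\le2m_\e(B_0)<\infty$ for small $\e$, as claimed.

By Lemmas \ref{lem.ent} and \ref{lem.max} again, $m_\e/m_\e(Y)$ converges to the $L$-invariant probability measure as $\e\to0$.
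Therefore $\nu_\e/m_\e(Y)$ converges vaguely to a nonzero $L$-invariant measure on $\cO$.
This limit is $\beta$-conformal, so $\beta=2$ by Lemma \ref{lem.haar}.
This contradicts Proposition \ref{prop.conf}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.main}}
Suppose that $\Ga$ is not a lattice.
Proposition \ref{prop.period} gives a Zariski dense subgroup $\Ga'<\Ga$ containing $\Ga\cap H$, and a nontrivial $z\in Z$ normalizing it.
The normalizer of a Zariski dense discrete subgroup of $G$ is discrete, since its identity component centralizes that subgroup.
So $\Ga''=\langle\Ga',z\rangle$ is discrete.
It contains the lattice $(\Ga\cap H)\times\langle z\rangle$ of $L$.
By Theorem \ref{thm.L}, $\Ga''$ is a lattice of $G$.
It has property (T), so its cyclic quotient $\Ga''/\Ga'$ is finite.
Thus $\Ga'$ is a lattice, and so is $\Ga$, a contradiction.
\qed

\subsection*{Proof of Theorem \ref{thm.meas}}
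Clearly (1) implies (3).
The connected upper triangular subgroup is epimorphic in $H$, so (3) implies (2) by Mozes' theorem \cite{Mo}.

Assume (2).
By Ratner's theorem \cite{Ra}, an ergodic $H$-invariant probability measure is homogeneous.
So, after conjugating $\Ga$, there is a closed connected subgroup $S\supset H$ such that $\Ga\cap S$ is a lattice of $S$.
The unimodular closed connected subgroups containing $H$ are $H$, $L$, $G$, and the two groups $H\ltimes\R^2$.
If $S=H$ or $S=L$, apply Theorem \ref{thm.main} or Theorem \ref{thm.L}.
If $S=H\ltimes\R^2$, then $\Ga$ meets the radical $\R^2$ in a lattice \cite[Ch.~VIII]{Rag}, and Theorem \ref{thm.horo} applies.
In all cases (1) holds.

Finally, the closure of a bounded $H$-orbit is compact and $H$-invariant.
It carries a measure as in (3), because the upper triangular group is amenable.
\qed

\subsection*{Proof of the corollaries}
Suppose that a lattice $\Delta$ of $H$ lies in a Zariski dense discrete group $\Ga$.
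By Theorem \ref{thm.main} and Margulis' arithmeticity theorem \cite{Mar}, $\Ga$ is an arithmetic lattice.
By Borel density, $H$ is defined over the field of definition of $\Ga$, so $\Ga\cap H$ is arithmetic.
It contains $\Delta$ with finite index.
This proves Corollary \ref{cor.arith}.

In Corollary \ref{cor.gen}, the group generated by $\Delta$ and $\ga\Delta\ga^{-1}$ is Zariski dense by \eqref{eq.kappa} and Lemma \ref{lem.generic}.
It is therefore a lattice by Theorem \ref{thm.main}, and has finite index in $\Lambda$.
\qed

\end{document}
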